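\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\nr}{N_{\mathbb R}}
\newcommand{\mr}{M_{\mathbb R}}
\newcommand{\cz}{\mathcal Z}
\newcommand{\cp}{\mathcal P}
\newcommand{\cm}{\mathcal M}
\newcommand{\hf}{\mathbf H\mathfrak F}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\cd}{cd}

\title{Final singularities of wave fronts and the Cremona groups}
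\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The paper studies how the last moment of a wave front depends on the initial data. For a uniruled variety $X$ the front is an ample class moving in the direction of the canonical class, and its final singularity is a terminal Fano variety over a subfield of $\C(X)$. We show that these Fano varieties are the cells of a contractible polyhedral complex whose dimension is bounded in terms of $\dim X$. Thus the Cremona group of any rank acts on a finite-dimensional contractible complex, and each stabilizer is an extension of a birational group of smaller dimension by a linear group. We deduce that every countable group of birational transformations of a complex variety is hierarchically decomposable in the sense of Kropholler, and we bound cohomological dimensions of subgroups of the Cremona groups. For tropical wave fronts in $\R^n$ the same method shows that terminal toric Fano varieties compute the rational cohomology of $\SL_n(\Z)$ and satisfy a mass formula.
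\end{abstract}
\maketitle

\section{Introduction}
A {\em tropical wave front} is obtained from a convex domain by pushing each of its rational support lines inwards with unit lattice speed. Mikhalkin and Shkolnikov \cite{MS} showed that a bounded planar front collapses in finite time to a point or an interval, and listed the ways in which this happens. The collapses to a point are indexed by the sixteen reflexive polygons. Before the collapse, the front is the moment polygon of a toric surface whose symplectic class moves in the direction of the canonical class.

In this last form the evolution needs neither a torus action nor dimension two. An ample class $L$ on a smooth projective variety moves along the ray $L+tK$. If the variety is uniruled, the ray leaves the pseudo-effective cone at a {\em final time}. What remains at that moment is a fibration whose generic fibre is a Fano variety, and we regard this fibre as the {\em final singularity} of the front.

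How do the final singularities of different fronts fit together? A list like the sixteen polygons is out of reach in high dimension, but this question has a uniform answer. Initial data can be added, so they form a convex set. We show that this convexity makes the space of final singularities contractible.

Let $X$ be a uniruled variety of dimension $n$. A {\em Fano structure} on $X$ is a terminal Fano variety $F$ over a proper subfield $E\supset\C$ of $\C(X)$, with function field $\C(X)$. Our main result, Theorem \ref{thm-main}, says that {\em the Fano structures on $X$ are the cells of a contractible polyhedral complex $\cz(X)$}. The cell of $F$ has dimension $\operatorname{rank}\Cl(F)-1$. By boundedness of Fano varieties, $\dim\cz(X)$ is bounded in terms of $n$. For example, $\cz(\PP^2)$ has dimension $8$.

The group $\Bir(X)$ acts on $\cz(X)$, and the stabilizer of a cell is an extension of a subgroup of $\Aut_\C(E)$ by a linear group. Since $E$ has smaller transcendence degree, we can study infinite groups of birational maps by induction on dimension. Theorem \ref{thm-hf} states that {\em every countable group of birational transformations of any complex variety lies in Kropholler's class $\hf$}. In particular, a torsion-free such group of type $\mathrm{FP}_\infty$ has finite cohomological dimension, as is the case for linear groups. Theorem \ref{thm-cd} is a quantitative version for the Cremona group $\Bir(\PP^n)$. It implies that a subgroup whose non-trivial elements all have exponential degree growth has cohomological dimension bounded in terms of $n$ alone.

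For tropical fronts in $\R^n$ the Cremona group is replaced by $\GL_n(\Z)$, and the argument is elementary. Theorem \ref{thm-mass} shows that terminal Fano polytopes form a chain complex computing $H^*(\SL_n(\Z);\Q)$. Its Euler characteristic gives a mass formula: for $n\ge3$,
$$\sum_P\frac{(-1)^{\#\text{vertices of }P}}{|\Aut P|}=0,$$
where $P$ runs over the isomorphism classes of $n$-dimensional terminal Fano polytopes.

Part I proves the convexity principle and applies it to tropical fronts. Part II constructs the complex $\cz(X)$, using only Lemma \ref{lem-convex} from Part I. Part III contains the applications to groups.

The closest earlier work concerns the Sarkisov program. Wright \cite{W} constructed a simply connected $2$-complex for $\Bir(\PP^2)$. Hacon and McKernan \cite{HM} connected any two birational Mori fibre spaces by varying an ample class on a common resolution. Relations were described by Kaloghiros \cite{Kal}, Lamy and Zimmermann \cite{LZ}, and Blanc, Lamy and Zimmermann \cite{BLZ}. Yang He \cite{He} extended these results to a contractible complex. We borrow the use of finite-dimensional families of ample classes from this line of work. The cells in \cite{He} are fibrations together with all their degenerate fibres. That complex is infinite-dimensional already for $\PP^2$, because a conic bundle may have any number of singular fibres. The new point here is that a contractible complex can be built from generic fibres alone. This is what makes it finite-dimensional, and Part III depends on that.

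Our cells are faces of the cone of movable curves. The relation between the extremal rays of this cone and Mori fibre spaces is due to Batyrev \cite{Bat}, Araujo \cite{Ar} and Lehmann \cite{Le}. In the toric case, a polytope spanned by the normals of the final locus appears in polyhedral adjunction theory \cite{DHNP}, and Miura \cite{Mi} proved that terminal polygons are connected through inclusions. Our passage from a cell complex to the cohomology of $\SL_n(\Z)$ follows the one used for Voronoi's perfect forms \cite{LS}.

Varieties are complex unless another field is named. We use the terminology of \cite{KoM}. A Fano variety is normal, projective and geometrically integral, with ample $\Q$-Cartier anticanonical divisor. It need not be $\Q$-factorial.

\ \\

\noindent{\bf\Large Part I. Final singularities of tropical fronts.}
\section{A convexity principle}
A {\em polyhedral complex} is a collection of non-empty convex polytopes in a real vector space, called cells. It must contain the non-empty faces of its cells, and two cells that meet must meet in a common face. The union of the cells is given the weak topology. By barycentric subdivision it is homeomorphic to the order complex $|\cp|$ of the poset $\cp$ of cells.

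\begin{lemma}\label{lem-convex}
Let $\cp$ be a non-empty collection of polytopes in a real vector space, ordered by inclusion. Suppose that for any $\sigma_1,\dots,\sigma_m\in\cp$ there are a finite set $V$ and linear functions $L_1,\dots,L_m$ on its span with the following properties, where $Z(L)$ is the convex hull of the minimizers of $L$ on $V$:
\begin{itemize}
\item[(a)] $Z(L_i)=\sigma_i$ for all $i$;
\item[(b)] $Z(L)\in\cp$ for every convex combination $L$ of $L_1,\dots,L_m$.
\end{itemize}
Then $|\cp|$ is contractible.
\end{lemma}
\begin{proof}
Let $\mathcal Q=\{\sigma_1,\dots,\sigma_m\}$ be a finite subposet. Every compact subset of $|\cp|$ lies in some such $|\mathcal Q|$, so it suffices to show that the inclusion $|\mathcal Q|\subset|\cp|$ is null-homotopic.

Regard $|\mathcal Q|$ as a subcomplex of the simplex $\Delta$ with vertex set $\mathcal Q$. For $c\in\Delta$ put $L_c=\sum c_iL_i$. The linear equations $L_c(\alpha)=L_c(\alpha')$, $\alpha,\alpha'\in V$, cut $\Delta$ into polytopes. On the relative interior of each of them $Z(L_c)$ is constant, and on its boundary $Z(L_c)$ can only be larger. By (b) we get an order-reversing map from the poset of these polytopes to $\cp$, and hence a continuous map $f\colon\Delta\to|\cp|$.

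Let $c$ lie in a simplex of $|\mathcal Q|$, that is, in the face of $\Delta$ spanned by a chain. Let $\sigma_j$ be the smallest member of the chain with $c_j>0$. By (a), the points of $V\cap\sigma_j$ are exactly the common minimizers of the functions $L_i$ with $c_i>0$. Therefore $Z(L_c)=\sigma_j$. It follows that $f$ maps every simplex of $|\mathcal Q|$ into itself, so $f$ is homotopic on $|\mathcal Q|$ to the inclusion. As $f$ extends over $\Delta$, the inclusion is null-homotopic.
\end{proof}

\section{Tropical fronts at the final time}
Let $N$ and $M$ be dual lattices of rank $n\ge1$. A basis gives Euclidean norms on $\nr$ and $\mr$. For a compact convex set $\Phi\subset\nr$ with non-empty interior put
$$h_\Phi(\lambda)=-\min_\Phi\lambda,\qquad \ell_\lambda(p)=\lambda(p)+h_\Phi(\lambda),\qquad\lambda\in\mr.$$
As in \cite{MS}, the evolution of $\Phi$ in time $t\ge0$ is
$$\Phi(t)=\{p\in\Phi\ |\ \ell_\lambda(p)\ge t\ \text{ for all }\lambda\in M\setminus\{0\}\}.$$
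The final time $t_\Phi$ is the largest $t$ with $\Phi(t)\ne\emptyset$. It lies between the inradius and the diameter of $\Phi$. We need a uniform version of the Diophantine argument of \cite{MS}.

\begin{lemma}\label{lem-dirichlet}
For $r,C>0$ there is $\delta>0$ such that $\ell_\nu(p)\ge\delta|\nu|$ whenever $\operatorname{diam}\Phi\le C$, $p\in\Phi(r)$ and $\nu\in\mr$.
\end{lemma}
\begin{proof}
The function $\nu\mapsto\ell_\nu(p)$ is positively homogeneous and $C$-Lipschitz. Let $|\nu|=1$ and $\eta=\min(\frac12,\frac r{2C})$. By the pigeonhole principle there are $\lambda\in M$ and an integer $1\le j\le J$ with $|\lambda-j\nu|\le\eta$, where $J$ depends only on $\eta$ and $n$. Then $\lambda\ne0$, and so $r\le\ell_\lambda(p)\le J\ell_\nu(p)+r/2$.
\end{proof}

\begin{definition}
A lattice polytope $P\subset\mr$ of positive dimension is {\em terminal} if the origin lies in its relative interior and all its other lattice points are vertices. We put $\rho(P)=\#\{\text{vertices of }P\}-\dim P$.
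\end{definition}
The cones over the faces of $P$ define a terminal toric Fano variety of dimension $\dim P$, whose class group has rank $\rho(P)$. We allow $\dim P<n$.

A {\em balanced measure} is a finitely supported probability measure on $M\setminus\{0\}$ with barycentre $0$. The balanced measures supported on the vertices of $P$ form a polytope $Z_P$ of dimension $\rho(P)-1$. Its faces are the polytopes $Z_{P'}$ for terminal $P'\subset P$. The intersection $Z_P\cap Z_{P'}$ consists of the measures supported on the common vertices. Thus the $Z_P$ form a polyhedral complex $\cz(M)$, on which $\GL(M)$ acts.

Let $Z(\Phi)$ be the set of balanced measures $\alpha$ that minimize $\sum\alpha_\lambda h_\Phi(\lambda)$. We call $\Phi$ {\em smooth} if $h_\Phi(\lambda+\mu)<h_\Phi(\lambda)+h_\Phi(\mu)$ for all linearly independent $\lambda,\mu$. Since $h_\Phi$ is additive in $\Phi$, Minkowski combinations of smooth bodies are smooth.

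\begin{proposition}\label{prop-toricfinal}
If $\Phi$ is smooth then $Z(\Phi)=Z_P$ for a terminal polytope $P$. The vertices $\lambda$ of $P$ satisfy $\ell_\lambda=t_\Phi$ on $\Phi(t_\Phi)$. Every terminal polytope arises in this way.
\end{proposition}
\begin{proof}
Take $p\in\Phi(t_\Phi)$ and put $A=\{\lambda\in M\ |\ \ell_\lambda(p)=t_\Phi\}$. By Lemma \ref{lem-dirichlet}, $p$ is an interior point of $\Phi$, and only finitely many $\ell_\lambda$ take values below $t_\Phi+1$ near $p$. The convex hull of $A$ contains $0$, since otherwise a small displacement of $p$ would increase $\min_{\lambda\ne0}\ell_\lambda$. For a balanced measure $\alpha$ we have
$$\sum\alpha_\lambda h_\Phi(\lambda)=\sum\alpha_\lambda\ell_\lambda(p)\ge t_\Phi,$$
with equality exactly when $\alpha$ is supported on $A$.

Let $P$ be the convex hull of the supports of all such $\alpha$. It has $0$ in its relative interior. It is contained in the strictly convex body $\{\lambda\ |\ \ell_\lambda(p)\le t_\Phi\}$, whose interior has no non-zero lattice points. So every non-zero lattice point of $P$ is an extreme point of this body, and hence a vertex of $P$. Thus $P$ is terminal and $Z(\Phi)=Z_P$.

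Conversely, let $P$ be terminal, and let $Q_0$ be the convex hull of $P$ and a small cube centred at $0$. It has the same lattice points as $P$, and the vertices of $P$ are vertices of $Q_0$. Let $Q$ be the intersection of all balls of radius $R$ containing $Q_0$. For large $R$ the body $Q$ is strictly convex, has the same lattice points, and has the vertices of $P$ on its boundary. Put $\Phi=\{p\ |\ \lambda(p)\ge-1\text{ for }\lambda\in Q\}$. Then $h_\Phi$ is the gauge of $Q$. So $\Phi$ is smooth, and $h_\Phi\ge1$ on $M\setminus\{0\}$, with equality exactly at the vertices of $P$. Hence $Z(\Phi)=Z_P$.
\end{proof}

\begin{theorem}\label{thm-toric}
The complex $\cz(M)$ is contractible.
\end{theorem}
\begin{proof}
Given terminal polytopes $P_1,\dots,P_m$, choose smooth $\Phi_i$ with $Z(\Phi_i)=Z_{P_i}$. Put $L_i(\alpha)=\sum\alpha_\lambda h_{\Phi_i}(\lambda)$. The Minkowski convex combinations $\Phi$ of the $\Phi_i$ are smooth, with diameter at most some $C$ and inradius at least some $r>0$. By Lemma \ref{lem-dirichlet} and Proposition \ref{prop-toricfinal}, all measures in all the $Z(\Phi)$ are supported in the ball of radius $C/\delta$. The balanced measures supported in this ball form a polytope. Apply Lemma \ref{lem-convex}, taking for $V$ the set of its vertices.
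\end{proof}

\section{A mass formula for Fano polytopes}
Let $n\ge2$. The Tits building $T$ is the order complex of the poset of proper non-zero rational subspaces of $\mr$. By the Solomon--Tits theorem, its only non-zero reduced homology group is the Steinberg module $\St=\widetilde H_{n-2}(T)$. Put $\nu=n(n-1)/2$. Borel--Serre duality \cite{BS} states that
\begin{equation}\label{eq-bs}
H_j(\Gamma;\St\otimes\Q)\cong H^{\nu-j}(\Gamma;\Q)
\end{equation}
for every subgroup $\Gamma\subset\SL_n(\Z)$ of finite index.

Let $\cz^\infty\subset\cz(M)$ be the union of the cells $Z_P$ with $\dim P<n$, and let $C_*$ be the cellular chain complex of the pair $(\cz(M),\cz^\infty)$. The group $C_{\rho-1}$ is generated by the oriented cells of the $n$-dimensional terminal polytopes with $\rho(P)=\rho$. The differential deletes one vertex at a time. These polytopes have finite stabilizers $\Aut P\subset\GL(M)$, and they fall into finitely many $\GL(M)$-orbits \cite{LaZ}.

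\begin{theorem}\label{thm-mass}
The homology of $C_*$ is $\St$, concentrated in degree $n-1$. Consequently,
$$H_{\rho-1}(\Q\otimes_{\SL(M)}C_*)\cong H^{\frac{n(n+1)}2-\rho}(\SL_n(\Z);\Q).$$
Furthermore, summing over the $\GL(M)$-orbits of $n$-dimensional terminal polytopes, we have
\begin{equation}\label{eq-mass}
\sum_P\frac{(-1)^{\rho(P)-1}}{|\Aut P|}=\begin{cases}-\frac1{24}&\text{if }n=2,\\ \ \ 0&\text{if }n\ge3.\end{cases}
\end{equation}
\end{theorem}
\begin{proof}
The map $P\mapsto\operatorname{span}P$ is an equivariant order-preserving map from the cells of $\cz^\infty$ to the proper subspaces. The cells that go to subspaces of a given $\Lambda$ form the complex $\cz(M\cap\Lambda)$, which is contractible by Theorem \ref{thm-toric}. By Quillen's fibre lemma \cite[Proposition 1.6]{Q}, the map is a homotopy equivalence $\cz^\infty\to T$. Since $\cz(M)$ is contractible, $H_j(C_*)=\widetilde H_{j-1}(T)$. This proves the first claim.

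The stabilizers are finite, so $C_*\otimes\Q$ consists of projective $\Q\Gamma$-modules for every $\Gamma$ as in \eqref{eq-bs}. Therefore
$$H_j(\Q\otimes_\Gamma C_*)\cong H_{j-n+1}(\Gamma;\St\otimes\Q)\cong H^{\nu+n-1-j}(\Gamma;\Q).$$
For $\Gamma=\SL(M)$ this is the second claim.

Now take $\Gamma$ torsion-free, of index $m$ in $\GL(M)$. The orbit of $P$ splits into $m/|\Aut P|$ free $\Gamma$-orbits. Comparing Euler characteristics, we see that the sum in \eqref{eq-mass} equals $(-1)^{\nu+n-1}\chi(\Gamma)/m$. The number $\chi(\Gamma)/m=\chi(\GL_n(\Z))$ is $-\frac1{24}$ for $n=2$ and $0$ for $n\ge3$, see \cite{Ha}.
\end{proof}

\begin{example}
Five of the sixteen reflexive polygons are terminal. They correspond to $\PP^2$, $\PP^1\times\PP^1$ and the blow-ups of $\PP^2$ at one, two and three points. In this order, \eqref{eq-mass} reads
$$\frac16-\frac18-\frac12+\frac12-\frac1{12}=-\frac1{24}.$$
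For $n=3$ the formula is a relation among the $634$ polytopes classified by Kasprzyk \cite{Kas}.
\end{example}

\ \\

\noindent{\bf\Large Part II. The Fano complex of a function field.}
\section{The final time of an ample class}
Fix a uniruled variety $X$ of dimension $n$ and put $\K=\C(X)$. A {\em model} is a smooth projective variety $Y$ together with an identification $\C(Y)=\K$. A {\em prime divisor} is a prime divisor on some model, identified with its valuation.

Let $N^1(Y)$ and $N_1(Y)$ be the real spaces of divisors and curves modulo numerical equivalence. For a morphism of models $\pi\colon Y'\to Y$, the transpose of $\pi_*\colon N^1(Y')\to N^1(Y)$ embeds $N_1(Y)$ into $N_1(Y')$. The image consists of the classes orthogonal to all $\pi$-exceptional prime divisors. Let $N_1(\K)$ be the union of the spaces $N_1(Y)$ under these embeddings. The group $\Bir(X)=\Aut_\C(\K)$ acts on it linearly.

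A class $\alpha\in N_1(Y)$ is {\em movable} if it is non-negative on the pseudo-effective cone. This property, the number $K\cdot\alpha$, and the number $D\cdot\alpha$ for a prime divisor $D$ on $Y$ do not change on higher models. The role of the balanced measures is played by
$$\cm=\{\alpha\in N_1(\K)\ |\ \alpha\text{ is movable},\ K\cdot\alpha=-1\}.$$

Let $L\in N^1(Y)$ be ample. As $X$ is uniruled, $K_Y$ is not pseudo-effective, and there is a {\em final time}
$$t_L=\max\{t\ |\ L+tK_Y\text{ is pseudo-effective}\}\in(0,\infty).$$
The movable classes orthogonal to $L+t_LK_Y$ form a non-zero closed cone. On this cone, away from $0$, the class $L$ is positive, and so $K_Y$ is negative. Its section
$$Z(L)=\{\alpha\in\cm\cap N_1(Y)\ |\ L\cdot\alpha=t_L\}$$
is therefore non-empty, compact and convex. It is the set of minimizers of $L$ on $\cm\cap N_1(Y)$.

\begin{lemma}\label{lem-lift}
Let $\pi\colon Y'\to Y$ be a morphism of models and $L$ an ample class on $Y$. Then $Z(L)=Z(L')$ for some ample class $L'$ on $Y'$.
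\end{lemma}
\begin{proof}
The divisor $R=K_{Y'}-\pi^*K_Y$ is effective, and its components are all the exceptional prime divisors. Since $Y$ is smooth, there is an effective exceptional divisor $\Xi$ with $-\Xi$ ample over $Y$. For small $\varepsilon>0$ the class $L'=\pi^*L-\varepsilon\Xi$ is ample, and
$$L'+t_LK_{Y'}=\pi^*(L+t_LK_Y)+(t_LR-\varepsilon\Xi).$$
The last term is effective with the same support as $R$. So the sum is pseudo-effective. A movable class is orthogonal to it if and only if it belongs to $N_1(Y)$ and is orthogonal to $L+t_LK_Y$. Hence $t_{L'}=t_L$ and $Z(L')=Z(L)$.
\end{proof}

We use the following consequence of \cite[Corollary 1.1.5]{BCHM}: {\em near $L+t_LK_Y$, the pseudo-effective cone coincides with a rational polyhedron.} To obtain it, write $L/t_L\equiv A+\sum b_iH_i$. Here $A$ is a small general ample $\Q$-divisor, the $H_i$ are general very ample divisors forming a basis of $N^1(Y)$, and $0<b_i<1$. The cited result says that the points $(b_i)$ of the unit cube with $K_Y+A+\sum b_iH_i$ pseudo-effective form a rational polytope.

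\begin{lemma}\label{lem-local}
The set $Z(L)$ is a polytope. For $L'\in N^1(Y)$ close to $L$, the set $Z(L')$ is the face of $Z(L)$ on which $L'$ is minimal. Moreover, $Z(L)=Z(L_1)$ for an ample rational class $L_1$ with $t_{L_1}=1$.
\end{lemma}
\begin{proof}
Near $D_0=L+t_LK_Y$ the pseudo-effective cone coincides with its tangent cone at $D_0$. The tangent cone is rational polyhedral, and its dual is the cone over $Z(L)$. So $Z(L)$ is a polytope.

Put $t'=\min_{Z(L)}L'$. If $L'$ is close to $L$ then $L'+t'K_Y$ is close to $D_0$ and lies on the boundary of the tangent cone. Thus $t'=t_{L'}$. The supporting functionals of the two cones at this point are the same, which gives the second claim.

For the last claim, take a rational point $D_1$ close to $D_0$ in the smallest face of the tangent cone containing $D_0$, and a rational $t_1$ close to $t_L$. Put $L_1=D_1/t_1-K_Y$.
\end{proof}

\begin{proposition}\label{prop-contr}
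The polytopes $Z(L)$, for all ample classes $L$ on all models, form a contractible polyhedral complex $\cz(X)$ in $N_1(\K)$. It is invariant under $\Bir(X)$, and the fixed point set of every finite subgroup is contractible.
\end{proposition}
\begin{proof}
A face of $Z(L)$ is the locus where some $D\in N^1(Y)$ is minimal. By Lemma \ref{lem-local} it equals $Z(L+\varepsilon D)$ for small $\varepsilon>0$. By Lemma \ref{lem-lift}, any finitely many of the polytopes can be written as $Z(L_1),\dots,Z(L_m)$ with $L_i$ ample on a single model $Y$. If $Z(L_1)$ meets $Z(L_2)$, the intersection is the face of $Z(L_1)$ on which $L_2$ is minimal, and vice versa. So we have a polyhedral complex. Its invariance is clear from the construction.

The convex combinations of $L_1,\dots,L_m$ form a compact set of ample classes. Cover it by finitely many of the neighbourhoods given by Lemma \ref{lem-local}. Let $V\subset\cm\cap N_1(Y)$ be the set of vertices of the polytopes attached to their centres. For any convex combination $L$, the vertices of $Z(L)$ belong to $V$. Hence $Z(L)$ is the convex hull of the minimizers of $L$ on $V$, and Lemma \ref{lem-convex} shows that $\cz(X)$ is contractible.

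The fixed point set of a finite group $G$ is the order complex of the poset of $G$-invariant cells. Every model is dominated by one on which $G$ acts regularly. On such a model, invariant ample classes give invariant cells. Conversely, if $Z(L)$ is invariant then $Z(L)=Z(\sum_{g\in G}g^*L)$. So the same argument applies with invariant classes $L_i$.
\end{proof}

\section{Final singularities are Fano varieties}
\begin{definition}
A {\em Fano structure} on $\K$ consists of a field $\C\subset E\subsetneq\K$ and a Fano variety $F$ over $E$ with terminal singularities, together with an identification $E(F)=\K$. Two structures are the same if they have the same $E$ and the induced birational map is an isomorphism. We put $\rho(F)=\operatorname{rank}\Cl(F)$.
\end{definition}
The prime divisors of $F$ are prime divisors of $\K$ in the sense of the previous section. They determine the structure. Indeed, $E$ is the set of functions with no poles along them. Two Fano varieties over $E$ with the same prime divisors have the same anticanonical ring, and so coincide.

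The {\em support} of a cell $\sigma$ of $\cz(X)$ is the set of prime divisors $D$ such that $D\cdot\alpha>0$ for some $\alpha\in\sigma$.

\begin{proposition}\label{prop-fano}
The support of any cell $\sigma$ is the set of prime divisors of a Fano structure $(E,F)$. We have $\dim\sigma=\rho(F)-1$ and
\begin{equation}\label{eq-cell}
\sigma=\{\alpha\in\cm\ |\ D\cdot\alpha=0\text{ for all prime divisors $D$ not on $F$}\}.
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{lem-local}, $\sigma=Z(L)$ for an ample $\Q$-divisor $L$ on a model $Y$, with $t_L=1$.

{\em The front just before the final time.} Run the $K_Y$-minimal model program with scaling of $L$. It ends with a Mori fibre space \cite[Corollaries 1.3.3 and 1.4.2]{BCHM}. Along the way, the least $s$ for which $K+sL$ is nef decreases to the pseudo-effective threshold $s=1$. Stop at the first variety $Y'$ where this value is reached, and let $L'$ be the transform of $L$.

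The variety $Y'$ is $\Q$-factorial and terminal, and $K_{Y'}+sL'$ is nef for $1\le s\le1+\varepsilon$. All the steps made so far were negative for $K+L$. Hence, on any model $W$ with morphisms $p\colon W\to Y$ and $q\colon W\to Y'$, we have
\begin{equation}\label{eq-zar}
K_W+p^*L=q^*(K_{Y'}+L')+R,
\end{equation}
where $R$ is effective and its components are all the $q$-exceptional prime divisors. Those coming from $Y$ appear by negativity, and the others appear in $K_W-p^*K_Y$.

For rational $s\in[1,1+\varepsilon]$, the divisor $K_{Y'}+sL'$ is semiample by the base point free theorem for klt pairs with big boundary \cite[Corollary 3.9.2]{BCHM}. In particular $K_{Y'}+L'\sim_\Q f^*H$, where $f\colon Y'\to B$ has connected fibres, $B$ is normal and $H$ is ample. As $K_Y+L$ is not big, $\dim B<n$.

{\em The Fano variety.} Put $E=\C(B)$, and let $F'$ be the generic fibre of $f$. On $F'$ we have $L'\sim_\Q-K_{F'}$ and $K_{F'}+sL'\sim_\Q(s-1)L'$. So $-K_{F'}$ is big and semiample, and defines a crepant birational morphism $F'\to F$ onto a Fano variety.

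We claim that this morphism is small. Otherwise some prime divisor $D\subset Y'$ has a curve $\Gamma\subset D$ with $L'\cdot\Gamma=0$ through its general point. Let $\widetilde\Gamma\subset W$ be the strict transform. It is not contracted by $p$, because $D$ is the transform of a divisor on $Y$. By the negativity lemma, $q^*L'-p^*L$ is effective and $q$-exceptional, so its support does not contain $\widetilde\Gamma$. Thus $L'\cdot\Gamma\ge p^*L\cdot\widetilde\Gamma>0$, a contradiction. Hence $F$ is terminal and has the same prime divisors as $F'$.

{\em The cell.} As in Lemma \ref{lem-lift}, $\sigma$ consists of the classes in $\cm\cap N_1(W)$ orthogonal to $K_W+p^*L$. By \eqref{eq-zar} these are the classes orthogonal to $q^*f^*H$ and to all $q$-exceptional divisors. Call a divisor on $W$ vertical if it does not dominate $B$. A multiple of $q^*f^*H$ is equivalent to an effective vertical divisor, which can be chosen to contain any given vertical prime divisor. So $\sigma=\cm\cap U^\perp$, where $U\subset N^1(W)$ is spanned by the prime divisors of $W$ that are not on $F$. Since $W$ can be arbitrarily high, this proves \eqref{eq-cell}.

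The quotient of $\Cl(W)$ by these prime divisors is $\Cl(F')=\Cl(F)$. The variety $F'$ is $\Q$-factorial, and $H^1(F',\mathcal O)=0$ by Kawamata--Viehweg vanishing. So numerically trivial divisors on $F'$ are torsion, and
$$N^1(W)/U=N^1(F')=\Cl(F)\otimes\R.$$

Put $m=\dim F$. For a very ample divisor $A$ on $Y'$, intersect a general fibre of $f$ with $m-1$ general members of $|A|$. The resulting curve avoids the locus over which $q$ is not an isomorphism. Its lift to $W$ is movable, is orthogonal to $U$, and meets every prime divisor of $F$. It has negative canonical degree, as $-K_{F'}$ is big. So a positive multiple of its class lies in $\sigma$, and the support of $\sigma$ is as claimed.

As a functional on $N^1(F')$, this curve is $D\mapsto D\cdot A^{m-1}$. Suppose that $D$ is killed by all these functionals. If $m=1$ then $D=0$. If $m\ge2$, polarization in $A$ gives $D^2\cdot A^{m-2}=0$, since $N^1(Y')\to N^1(F')$ is onto. Then $D=0$ by the Hodge index theorem. Thus $\sigma$ spans $U^\perp$, which has dimension $\rho(F)$, and $\dim\sigma=\rho(F)-1$.
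\end{proof}

\begin{proposition}\label{prop-onto}
Every Fano structure $(E,F)$ on $\K$ comes from a cell.
\end{proposition}
\begin{proof}
Take a resolution $\mu\colon W_E\to F$ that is an isomorphism over the smooth locus and carries an effective exceptional divisor $\Xi$ with $-\Xi$ ample over $F$. For small rational $\varepsilon>0$ the divisor $A=-\mu^*K_F-\varepsilon\Xi$ is ample. As $F$ is terminal, $R=K_{W_E}+A$ is then effective, and its components are all the exceptional prime divisors.

Let $B$ be smooth and projective with $\C(B)=E$. Embed $W_E$ into $\PP^k_E$ by a multiple of $A$, take the closure in $\PP^k\times B$, and resolve it without changing the generic fibre. We obtain a model $g\colon W\to B$. After a correction by a vertical divisor, $A$ extends to a $g$-ample $\Q$-divisor on $W$. For a sufficiently ample $H$ on $B$, the divisor $L=A+g^*H$ is ample, and
$$K_W+L\sim_\Q\overline R+\Theta+g^*H',$$
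with $\Theta$ effective and vertical and $H'$ ample.

A movable class on $W$ is orthogonal to this divisor if and only if it is orthogonal to all prime divisors of $W$ that are not on $F$. Spread $F$ out over an open subset of $B$. General complete intersection curves in a general fibre avoid the singular locus. They give such classes, positive on every prime divisor of $F$. Hence $t_L=1$, and the support of $Z(L)$ is the set of prime divisors of $F$.
\end{proof}

Let $d_n$ be the supremum of $\operatorname{rank}\Cl(F)-1$ over complex terminal Fano varieties with $1\le\dim F\le n$. By Birkar's theorem \cite{Bi}, these varieties form a bounded family. So their resolutions can be chosen with bounded second Betti numbers. The resolutions have irregularity zero, and hence $d_n<\infty$. We have $d_1=0$ and $d_2=8$.

\begin{theorem}\label{thm-main}
Let $X$ be a uniruled variety of dimension $n$. The group $\Bir(X)$ acts on a contractible polyhedral complex $\cz(X)$ of dimension at most $d_n$, and every finite subgroup has a contractible fixed point set. The cells are in equivariant bijection with the Fano structures $(E,F)$ on $\C(X)$. The cell $\sigma$ of $(E,F)$ has dimension $\rho(F)-1$, and its stabilizer fits into an exact sequence
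\begin{equation}\label{eq-stab}
1\to\Aut_E(F)\to\Bir(X)_\sigma\to\Aut_\C(E).
\end{equation}
\end{theorem}
\begin{proof}
Proposition \ref{prop-contr} gives the complex and the fixed point sets. A cell determines a Fano structure through its support. This map is equivariant, injective by \eqref{eq-cell}, and surjective by Proposition \ref{prop-onto}.

The algebraic closure $\overline E$ is isomorphic to $\C$ as an abstract field, and $F_{\overline E}$ is a terminal Fano variety. Therefore $\rho(F)\le\rho(F_{\overline E})\le d_n+1$. Finally, an element that stabilizes $\sigma$ preserves $E$ and induces an automorphism of the scheme $F$. This gives \eqref{eq-stab}.
\end{proof}

\begin{example}
The cells of $\cz(\PP^2)$ are the pencils of rational curves and the del Pezzo surfaces with a birational identification with $\PP^2$. A pencil is a vertex. A del Pezzo surface of degree $d$ is a cell of dimension $9-d$. The blow-up of a point is an edge from a plane to a pencil, and $\PP^1\times\PP^1$ is an edge between two pencils. The blow-up of two points is a triangle. Cutting it in two through the midpoint of its side $\PP^1\times\PP^1$ gives triangles of Wright's complex \cite{W}.
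\end{example}

\ \\

\noindent{\bf\Large Part III. Groups of birational transformations.}
\section{Hierarchical decomposition}
Kropholler's class $\hf$ is the smallest class of groups that contains the finite groups and has the following property. If a group $G$ has a finite-dimensional contractible $G$-CW-complex with all stabilizers in the class, then $G$ is in the class. It is closed under subgroups and extensions, and it contains all countable abelian groups and all countable linear groups in characteristic zero \cite{Kr,KM}.

\begin{theorem}\label{thm-hf}
For any complex variety $X$, every countable subgroup $G\subset\Bir(X)$ belongs to $\hf$.
\end{theorem}
\begin{proof}
We use induction on $\dim X$, the case of a point being trivial.

Let $X$ be uniruled. The barycentric subdivision of $\cz(X)$ is a finite-dimensional contractible $G$-CW-complex. Each of its stabilizers is contained in the stabilizer $G_\sigma$ of a cell. Consider the sequence \eqref{eq-stab}. The group $\Aut_E(F)$ is linear, as it acts projectively on a pluri-anticanonical embedding of $F$. The group $\Aut_\C(E)$ is $\Bir(B)$ for a variety $B$ with $\dim B<\dim X$. By induction, $G_\sigma$ is an extension of one group in $\hf$ by another. Hence $G\in\hf$.

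Let $X$ be non-uniruled. By \cite[Section 4]{PS}, we may assume that $X$ is projective, $\Q$-factorial and terminal, and that all its birational self-maps are isomorphisms in codimension one. Then $G$ acts on the lattice of Weil divisors modulo numerical equivalence, with image a countable linear group. An element of the kernel takes an ample divisor to an ample one, and so is an automorphism. The automorphisms that fix an ample numerical class form an algebraic group. By Chevalley's theorem, its identity component is an extension of an abelian variety by a linear group. So $G\in\hf$ in this case too.
\end{proof}

A group is of type $\mathrm{FP}_\infty$ if the trivial module $\Z$ has a resolution by finitely generated projective modules. Such a group is finitely generated. Kropholler and Mislin \cite{KM} proved that every group of this type in $\hf$ has a finite-dimensional classifying space for proper actions. We get the following statement.

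\begin{corollary}\label{cor-fp}
Every group of birational transformations of type $\mathrm{FP}_\infty$ acts with finite stabilizers on a finite-dimensional contractible complex. If it is torsion-free, its cohomological dimension is finite.
\end{corollary}
For example, Thompson's group $\mathrm F$ is torsion-free, of type $\mathrm{FP}_\infty$ and of infinite cohomological dimension \cite{BG}. So it has no faithful birational action on a complex variety.

\section{Cohomological dimension}
Now let $X$ be rationally connected, for instance $X=\PP^n$.

\begin{definition}
A {\em Fano tower} is a chain of fields $$\C(X)=E_0\supsetneq E_1\supsetneq\dots\supsetneq E_r=\C$$ with a Fano structure $(E_{i+1},F_i)$ on each $E_i$, $i<r$. A group acting birationally on $X$ is {\em triangular} if it preserves a Fano tower.
\end{definition}
By \eqref{eq-stab}, a triangular subgroup of $\Bir(X)$ is an iterated extension of at most $n$ linear groups. Put $\bar d_n=d_1+\dots+d_n$.

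\begin{theorem}\label{thm-cd}
Let a group $G$ act birationally, not necessarily faithfully, on a rationally connected variety of dimension $n$. Then
$$\cd G\le\bar d_n+\sup\{\cd H\ |\ H\subset G\text{ is triangular}\}.$$
\end{theorem}
\begin{proof}
We use induction on $n$. For $n=0$ the group $G$ is itself triangular. If $n>0$ then the variety is uniruled.

By Quillen's inequality \cite{Se}, a group with a contractible equivariant CW-complex of dimension $d$ has cohomological dimension at most $d$ plus the supremum of the cohomological dimensions of the stabilizers. Applied to the barycentric subdivision of $\cz(X)$, it gives
$$\cd G\le d_n+\sup_\sigma\cd G_\sigma.$$
Let $(E,F)$ be the Fano structure of $\sigma$, and write $E=\C(B)$. The variety $B$ is dominated by $X$, so it is rationally connected, and $\dim B<n$. The group $G_\sigma$ acts birationally on $B$. A subgroup of $G_\sigma$ that is triangular on $B$ also preserves $(E,F)$, and so is triangular on $X$. The induction hypothesis for $G_\sigma$ completes the proof.
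\end{proof}

Let $\lambda_1(g)$ be the first dynamical degree of $g\in\Bir(X)$. For $X=\PP^n$ it equals $\lim_k(\deg g^k)^{1/k}$.

\begin{corollary}\label{cor-exp}
Let $X$ be rationally connected of dimension $n$, and let $G\subset\Bir(X)$ be a subgroup with $\lambda_1(g)>1$ for all $g\ne1$. Then $\cd G\le\bar d_n$.
\end{corollary}
\begin{proof}
Suppose that $g$ preserves a Fano structure $(\C(B),F)$ and induces $g_B\in\Bir(B)$. By the product formula of Dinh and Nguyen \cite{DN}, $\lambda_1(g)$ is the maximum of $\lambda_1(g_B)$ and the first relative dynamical degree. The latter equals $1$, because all iterates of $g$ preserve the ample class $-K_F$ of the generic fibre. Going down a tower, we see that $\lambda_1=1$ on every triangular group. So the only triangular subgroup of $G$ is trivial, and Theorem \ref{thm-cd} applies.
\end{proof}

The model for this statement is the theorem of Dinh and Sibony \cite{DS}, which bounds by $n-1$ the rank of a {\em commutative} group of {\em automorphisms} whose non-trivial elements have positive entropy. Corollary \ref{cor-exp} needs neither commutativity nor regularity. Its constant comes from boundedness of Fano varieties, and we do not claim that it is sharp.

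\end{document}
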